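\documentclass[10pt,twoside,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\introduce}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\CP}{\mathbf{CP}^2}
\newcommand{\CPbar}{\overline{\mathbf{CP}}{}^2}
\newcommand{\sur}{\rightsquigarrow}

\title{A characterization of open books in dimension $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed oriented smooth $4$-manifold admits an open book decomposition if and only if it is obtained by surgeries on $0$-spheres and circles from a disjoint union of $4$-dimensional graph manifolds and $T^3$-bundles over the circle. Consequently open books in dimension $4$ have non-negative Yamabe invariant and vanishing minimal volume entropy. This strengthens Kastenholz's theorem that their simplicial volume vanishes, and it shows that there are simply connected $4$-manifolds of signature zero without an open book decomposition. We also characterize the $4$-manifolds that become open books after a connected sum.
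\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a compact manifold and let $\Phi\colon P\to P$ be a diffeomorphism that is the identity near $B=\partial P$. Filling in the boundary of the mapping torus $T_\Phi$ gives the closed manifold
\[
  o(P,\Phi)=T_\Phi\cup_{S^1\times B}D^2\times B,
\]
the \introduce{open book} with \introduce{page} $P$, \introduce{binding} $B$ and \introduce{monodromy} $\Phi$. An open book decomposition of $M$ is a diffeomorphism $M\cong o(P,\Phi)$. All manifolds in this paper are smooth and compact. Pages and $4$-manifolds are oriented, and monodromies and surgeries respect the orientations. For the existence question it does not matter whether the binding is allowed to be empty (see Lemma~\ref{lem:surgery}).

Every closed oriented $3$-manifold is an open book \cite{Ale23}. Above dimension $4$, a simply connected manifold is an open book exactly if its signature vanishes \cite{Win73,Qui79}. For general fundamental groups the only obstruction in these dimensions is Quinn's asymmetric signature \cite{Qui79,Ran98}.

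In dimension $4$, Kastenholz \cite{Kas25} proved that open books have vanishing simplicial volume. Lawande and Saha \cite{LS25a} deduced that there are parallelizable $4$-manifolds without open books. Signatures with local coefficients give further obstructions in all even dimensions, see Manin, Tshishiku and Weinberger \cite{MTW26} and the work of Kotschick reported in \cite{LS25b}. None of these results says anything about simply connected manifolds of signature zero, and the characterization of $4$-dimensional open books is recorded as an open problem in \cite{LS25b}. Our first result is that the high-dimensional theory fails in two different ways.

\begin{theorem}\label{thm:nonexistence}\leavevmode
\begin{enumerate}[(i)]
\item A closed simply connected symplectic $4$-manifold with $b^+\geq2$ admits no open book decomposition. In particular there are simply connected $4$-manifolds of signature zero that are homeomorphic to open books but not diffeomorphic to any.
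\item There is a closed $4$-manifold $X$ with vanishing asymmetric signature and vanishing simplicial volume such that $X\#Y$ admits no open book decomposition for any closed $4$-manifold $Y$.
\end{enumerate}
\end{theorem}

Part (ii) without the condition on the simplicial volume is stated in \cite{Kas25}, with $X$ a product of two hyperbolic surfaces. Such a product is already excluded by the signatures in \cite{MTW26}, which obstruct open books in high dimensions as well. We therefore do not rely on the assertion that its asymmetric signature vanishes, and we use a different manifold.

Theorem~\ref{thm:nonexistence} comes from a description of all open books in dimension $4$. Let $T^3_-$ denote the mapping torus of $-\Id\colon T^2\to T^2$.

\begin{definition}
A closed connected $4$-manifold is a \introduce{graph manifold} if it can be cut along finitely many (possibly zero) disjoint copies of $T^3$ and $T^3_-$, the \introduce{walls}, into \introduce{pieces} each of which
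\begin{itemize}
\item carries a circle action without fixed points, or
\item is a circle bundle over a possibly non-orientable $3$-manifold.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:main}
A closed connected $4$-manifold admits an open book decomposition if and only if it can be obtained from a disjoint union of graph manifolds and $T^3$-bundles over $S^1$ by finitely many surgeries on $0$-spheres and circles.
\end{theorem}

The surgeries have codimension at least $3$, so several properties of graph manifolds pass to open books.

\begin{theorem}\label{thm:obstructions}
Let $M$ be a closed connected $4$-manifold with an open book decomposition.
\begin{enumerate}[(i)]
\item $M$ is covered by four open sets such that the fundamental group of each of their components has virtually abelian image in $\pi_1(M)$. Hence the minimal volume entropy and the simplicial volume of $M$ vanish. If $M$ is aspherical, then its $L^2$-Betti numbers and its Euler characteristic vanish.
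\item The Yamabe invariant of $M$ is non-negative.
\item For every smooth map from $M$ to a closed oriented surface of genus at least $2$, the class of a regular fiber in $H_2(\pi_1(M);\Z)$ is a sum of classes represented by maps of tori.
\end{enumerate}
\end{theorem}

Part (i) contains the main theorem of \cite{Kas25}, which we do not use. The conclusion $\chi(M)=0$ was obtained in \cite{LS25a} under the assumption of a conjecture of Gromov. For mapping tori of closed $3$-manifolds, the vanishing of the simplicial volume is due to Bucher and Neofytidis \cite{BN20}. The vanishing of their minimal volume entropy is due to Bargagnati, Casali, Milizia and Moraschini \cite{BCMM25}, who also construct covers by four sets when the fiber is prime.

Finally, the existence question up to connected sums, of which a study was announced in \cite{KS23}, has a homological answer.

\begin{theorem}\label{thm:stable}
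Let $M$ be a closed connected $4$-manifold with fundamental group $\pi$. The following are equivalent.
\begin{enumerate}[(i)]
\item $M\#Y$ is an open book for some closed $4$-manifold $Y$.
\item $M\#a\CP\#b\CPbar$ is an open book for some $a,b\geq0$.
\item The image of $[M]$ in $H_4(\pi;\Z)$ is represented by a map $G\to B\pi$, where $G$ is a disjoint union of graph manifolds and $T^3$-bundles over $S^1$.
\end{enumerate}
\end{theorem}

As in \cite{BN20,Kas25}, the analysis of an open book passes first to irreducible pages and then to their JSJ decompositions. Those papers keep track of a homology class and may replace the monodromy by a power. We keep track of the diffeomorphism type, so each simplification of the page has to be realized by surgeries. This is done in Section~\ref{sec:structure}. For the converse, in Section~\ref{sec:construction}, we construct open books on the pieces of a graph manifold with enough freedom on the boundary to glue them. Section~\ref{sec:applications} contains the proofs of the other theorems.

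\section{The structure of open books in dimension $4$}\label{sec:structure}

We write $M'\sur M$ if $M$ is obtained from $M'$ by surgeries on $0$-spheres and circles and by disjoint unions with $S^4$. Equivalently, some cobordism from $M'$ to $M$ has only handles of index at most $2$. In this section pages may be empty, disconnected or closed. Then $o(P,\Phi)$ is the disjoint union, over the $\Phi$-orbits of components of $P$, of the open books of the first return maps. We start with a standard observation (compare \cite{Hsu25}).

\begin{lemma}\label{lem:handle}
Suppose that $P$ is obtained from $P'$ by attaching handles of index at most $2$, and that $\Phi$ is the extension of $\Phi'$ by the identity. Then $o(P',\Phi')\sur o(P,\Phi)$.
\end{lemma}

\begin{proof}
Attaching a $k$-handle along $S^{k-1}\times D^{3-k}\subset\partial P'$ removes $S^{k-1}\times D^{3-k}\times D^2$ from the open book and inserts $D^k\times\partial(D^{3-k}\times D^2)$. This is a surgery on $S^{k-1}$.
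\end{proof}

\medskip
\paragraph{\textbf{Reducible pages}}
A diffeomorphism of a reducible $3$-manifold extends over a $4$-dimensional compression body, see Carvalho and Oertel \cite{CO05}, and \cite{BBS26} for a related statement about families. We include the argument, since we need it relative to the boundary.

\begin{proposition}\label{prp:reducible}
For every $(P,\Phi)$ there is a pair $(P',\Phi')$ such that all components of $P'$ are irreducible and $o(P',\Phi')\sur o(P,\Phi)$.
\end{proposition}

\begin{proof}
Let $S$ be a finite system of disjoint $2$-spheres in the interior of $P$, and let $P_S$ be the result of surgery on $S$. Call $S$ \introduce{complete} if all components of $P_S$ are irreducible, where $S^3$ and $D^3$ count as irreducible. Complete systems exist by the prime decomposition theorem. Let $W_S$ be obtained from $P\times[0,1]$ by attaching $3$-handles along $S\times\{1\}$ and capping off all $S^3$-components of $P_S$ by $4$-handles. We claim that, for complete $S$, the manifold $W_S$ is independent of $S$ up to diffeomorphisms that are the identity near $P\times\{0\}\cup\partial P\times[0,1]$.

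An isotopy of $S$ does not change $W_S$. If we add a disjoint sphere to a complete system $S$, then this sphere bounds a ball in $P_S$. So the larger system is complete, and the additional $3$-handle cancels against a $4$-handle. The attaching maps of the remaining $4$-handles are irrelevant by Cerf's theorem \cite{Cer68}. Hence $W_S$ is unchanged.

Now let $S$ and $S'$ be complete and transverse. If they are disjoint, we compare both with $S\cup S'$. Otherwise choose an innermost disk in $S'$, with boundary on a component $\sigma$ of $S$. Compressing $\sigma$ along it gives spheres $\sigma_1,\sigma_2$ disjoint from $S$ such that $\sigma\cup\sigma_1\cup\sigma_2$ bounds a thrice punctured $3$-sphere. Put $S''=(S\setminus\sigma)\cup\sigma_1\cup\sigma_2$. The sphere $\sigma$ bounds a ball in $P_{S''}$, so $P_{S''\cup\sigma}\cong P_{S''}\sqcup S^3$. As $S''\cup\sigma$ contains $S$, it is complete, and hence so is $S''$. Therefore $W_S\cong W_{S''\cup\sigma}\cong W_{S''}$. Since $S''$ meets $S'$ in fewer circles than $S$ does, the claim follows by induction.

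Fix a complete $S$, put $W=W_S$, and let $P'$ be $P_S$ without its $S^3$-components. The map $\Phi\times\Id$ extends to a diffeomorphism $W_S\to W_{\Phi(S)}$. By the claim, $\Phi$ therefore extends to a diffeomorphism $\Psi$ of $W$ that is the identity near $\partial P\times[0,1]$. Put $\Phi'=\Psi|_{P'}$. Then
\[
  T_\Psi\cup\bigl(D^2\times\partial P\times[0,1]\bigr)
\]
is a cobordism from $o(P',\Phi')$ to $o(P,\Phi)$. The manifold $W$ consists of a collar of $P'$, on which we may assume $\Psi$ to be a product, together with $0$- and $1$-handles. Cut the base circle of $T_\Psi$ into two intervals. Each $k$-handle of $W$ contributes a $k$-handle over the first interval and a $(k+1)$-handle over the second. So the cobordism has only handles of index at most $2$.
\end{proof}

\medskip
\paragraph{\textbf{Irreducible pages}}
We use the JSJ decomposition and the Geometrization Theorem in the following form, see \cite[Chapter~1]{AFW15}. A connected oriented irreducible $3$-manifold whose boundary is empty or consists of incompressible tori contains a minimal family of disjoint incompressible tori that cuts it into Seifert fibered and hyperbolic pieces. This family is unique up to isotopy.

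We also use Waldhausen's theorem \cite[Theorem~7.1]{Wal68}. Two orientation preserving diffeomorphisms of an oriented Haken manifold with incompressible boundary are isotopic if they are homotopic, and they are isotopic relative to the boundary if they are homotopic relative to the boundary. Together with Bieberbach's theorem, it implies that every diffeomorphism between closed oriented flat $3$-manifolds is isotopic to an affine one.

The next proposition rests on the observation from \cite{Kas25} that the monodromy is rigid near boundary components of higher genus. Our proof avoids the decomposition along annuli used there.

\begin{proposition}\label{prp:toral}
Let $P$ be irreducible with non-empty boundary. Then there is a pair $(R,\Psi)$ such that every component of $R$ is irreducible, $\partial R$ consists of incompressible tori, and $o(R,\Psi)\sur o(P,\Phi)$.
\end{proposition}

\begin{proof}
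Let $D$ be a compressing disk for $\partial P$. The disks $D$ and $\Phi(D)$ agree near their boundary, so by irreducibility they are isotopic relative to the boundary. We may thus assume that $\Phi$ is the identity near $D$. By Lemma~\ref{lem:handle} we can replace $P$ by the result of cutting along $D$. After finitely many such steps every component is a ball or has incompressible boundary without spheres. A ball contributes $S^4$ by \cite{Cer68} and can be discarded. It remains to treat a connected $P$ with incompressible boundary for which the union $F$ of the boundary components of genus at least $2$ is non-empty.

By Myers' theorem \cite{Mye82}, every connected oriented $3$-manifold without boundary spheres contains a knot whose exterior is irreducible and boundary-irreducible and contains only boundary parallel incompressible annuli and tori. This gives a connected manifold $H$ with these properties and with $\partial H=F\sqcup T_0$, where $T_0$ is a torus. Put
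\[
  \hat P=P\cup_F H,\qquad \hat\Phi=\Phi\cup\Id_H .
\]
Then $\hat P$ is irreducible, its boundary consists of incompressible tori, and $P$ and $H$ are $\pi_1$-injective in it. As $H$ contains no essential annuli or tori, the JSJ tori of $\hat P$ can be isotoped off $H$. So $H$ lies in a single JSJ piece $J$. A Seifert fibered manifold with non-empty boundary contains no closed incompressible surface of genus at least $2$, so $J$ is hyperbolic. Fix $x\in T_0$. The Kleinian group $\pi_1(H,x)\subset\pi_1(J,x)$ is non-elementary and contains $\Z^2$, so its centralizer in the isometry group of hyperbolic space is trivial.

After an isotopy supported in the interior, $\hat\Phi$ preserves the JSJ tori, and hence preserves $J\supset T_0$. The induced automorphism of $\pi_1(J,x)$ fixes $\pi_1(H,x)$ pointwise, so by Mostow--Prasad rigidity it is the identity. By Waldhausen's theorem the restriction to $J$ is isotopic to the identity. Let $J_0\supset H$ be obtained from $J$ by removing thin collars of the boundary tori other than $T_0$. Cutting off the isotopy in these collars, we obtain an isotopy from $\hat\Phi$ to a diffeomorphism $\Psi$ that is the identity near $J_0$. This isotopy is stationary near $\partial\hat P\setminus T_0$.

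Both $\hat\Phi$ and $\Psi$ are the identity on $H$. The track of $x$ under the isotopy is therefore a loop in $T_0$ that is central in $\pi_1(H,x)$, so it is null-homotopic. As $H$ is connected, the tracks of all points of $H$ are null-homotopic. Hence, for every path $\gamma$ in $P$ with endpoints on $\partial P$, the paths $\Phi\circ\gamma$ and $\Psi\circ\gamma$ are homotopic relative to their endpoints in $\hat P$. By $\pi_1$-injectivity they are so in $P$. Since $P$ is aspherical, $\Phi$ and $\Psi|_P$ are homotopic relative to $\partial P$, and thus isotopic relative to $\partial P$.

Let $R\subset P$ be the closure of $\hat P\setminus J_0$. It is bounded by incompressible tori, its components are irreducible, and it contains the support of $\Psi$. Every component of $J_0\cap P$ meets $F$, because $J_0$ is connected. Therefore $P$ is obtained from $R$ by attaching handles of index at most $2$, and Lemma~\ref{lem:handle} applies.
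\end{proof}

\medskip
\paragraph{\textbf{Pages bounded by tori}}
We collect what is needed about diffeomorphisms of geometric $3$-manifolds.

\begin{lemma}\label{lem:geometric}
Let $Z$ be connected, oriented and irreducible, with empty or incompressible toral boundary, and let $\Psi$ be an orientation preserving diffeomorphism of $Z$.
\begin{enumerate}[(a)]
\item If $Z$ is hyperbolic, then $\Psi$ is isotopic to an isometry, which is periodic.
\item If $Z$ is Seifert fibered, has non-empty boundary and is not $T^2\times[0,1]$, then $\Psi$ preserves the fibration up to isotopy.
\item If $Z\not\cong T^3$ is a closed Seifert fibered manifold or a torus bundle, then $\Psi$ is isotopic to a diffeomorphism that is periodic or preserves a Seifert fibration.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Mostow--Prasad rigidity together with \cite{Wal68,GMT03}. Part (b) is the uniqueness of Seifert fibrations \cite[Theorem~VI.18]{Jac80}. The twisted interval bundle over the Klein bottle is no exception, as its two fibrations have different bases.

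For (c) we go through the geometries. If $Z$ is spherical, then $\Psi$ is isotopic to an isometry \cite{McC02}, and every component of a compact Lie group contains an element of finite order. If $Z$ is flat, we may assume that $\Psi$ is affine. For $b_1(Z)=0$ the affine group is finite. For $b_1(Z)=1$ the map $\Psi$ preserves the unique parallel vector field up to a factor, and the flow lines of this field form a Seifert fibration. For the remaining Seifert fibered manifolds, $\Psi$ is homotopic to a fiber preserving diffeomorphism \cite[Theorem~3.9]{Sco83}, and homotopic diffeomorphisms are isotopic \cite{Wal68,Sco85,BO91}.

Finally let $Z$ be the mapping torus of an Anosov matrix $A$. Every outer automorphism of $\Z^2\rtimes_A\Z$ is induced by a map $(x,t)\mapsto(Cx+c,\pm t)$ with $CAC^{-1}=A^{\pm1}$ and $c\in T^2$ fixed by $A$. So we may assume that $\Psi$ has this form. The group $\langle A\rangle$ has finite index in its normalizer in $\mathrm{GL}_2(\Z)$, and $A$ has finitely many fixed points. Hence some power $\Psi^n$ is a time-$r$ map of the suspension flow. If $\Psi$ reverses the flow, then $r=0$. Otherwise its composition with the time-$(-r/n)$ map is periodic.
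\end{proof}

\begin{proposition}\label{prp:graph}
Let $R$ be connected and irreducible with empty or incompressible toral boundary. Then $o(R,\Phi)$ is a graph manifold or a $T^3$-bundle over $S^1$.
\end{proposition}

\begin{proof}
The neighborhood of the binding consists of copies of $D^2\times T^2$, which are circle bundles bounded by $T^3$. So it suffices to cut $T_\Phi$ into pieces, and for this we may change $\Phi$ by arbitrary isotopies. We make two observations.

First, the mapping torus of a periodic diffeomorphism is a piece, because the suspension flow is periodic and has no fixed points.

Second, the mapping torus of a diffeomorphism that preserves a Seifert fibration can be cut into pieces along walls. Indeed, after an isotopy the diffeomorphism preserves a union of fibered solid tori around the exceptional fibers. Outside these solid tori, the mapping torus is a circle bundle over the mapping torus of a surface. On the boundary of each solid torus the first return map preserves the slopes of the meridian and of the fiber, so it acts as $\pm\Id$. On the solid torus itself it is therefore isotopic to the identity or to an involution, and the first observation applies.

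If $R=T^3$ there is nothing to prove, and if $R=T^2\times[0,1]$ then $\Phi$ is isotopic to the identity. Lemma~\ref{lem:geometric} and the two observations settle all other cases in which $R$ is Seifert fibered, hyperbolic or a torus bundle. So assume that $R$ is none of these. Then its JSJ family is non-empty and no JSJ piece is $T^2\times[0,1]$.

We may assume that $\Phi$ preserves the JSJ tori and a product neighborhood of them. If a power of $\Phi$ preserves a JSJ torus and exchanges its sides, we replace this torus by the two boundary tori of its neighborhood. The resulting tori sweep out a hypersurface in $T_\Phi$. Each component is a torus bundle whose monodromy $A\in\mathrm{SL}_2(\Z)$ is induced by a first return map. By Lemma~\ref{lem:geometric}, $A$ has finite order if one of the adjacent JSJ pieces is hyperbolic, and it preserves the fiber slope of each adjacent Seifert fibered piece. If both pieces are Seifert fibered, then these slopes differ by minimality. Hence $A$ always has finite order, and $A=\pm\Id$ unless both adjacent pieces are hyperbolic.

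The first return map of the region between two parallel tori is isotopic to $(x,s)\mapsto(Cx,-s)$ on $T^2\times[-1,1]$, where $\det C=-1$ and $C^2=A$. The eigenvalues of $C$ are real, so they are $1$ and $-1$. Thus $A=\Id$, and $C$ preserves a fibration of $T^2$ by circles. So this region sweeps out a circle bundle. The JSJ pieces sweep out mapping tori to which the two observations apply.

It remains to remove the torus bundles for which $A$ has order $3$, $4$ or $6$. On each side of such a bundle lies the mapping torus of a periodic isometry of a hyperbolic piece. Normalize the suspension flows so that they cover the unit speed flow on the base circle of $T_\Phi$. On each side, the boundary component in question is the mapping torus of an isometry of a flat torus. It is therefore a flat manifold with $b_1=1$, on which the flow is generated by a parallel vector field. Isotope the gluing map to be affine. It then matches the two vector fields up to a factor. This factor is $1$, because the gluing map preserves the class in $H^1$ pulled back from the base circle. So the flows fit together across all of these torus bundles, and they define circle actions without fixed points on the resulting unions of mapping tori.
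\end{proof}

Propositions~\ref{prp:reducible}, \ref{prp:toral} and \ref{prp:graph} show that $G\sur o(P,\Phi)$ for a disjoint union $G$ of graph manifolds and $T^3$-bundles. Each added copy of $S^4$ can be produced by a surgery on a circle in the graph manifold $S^1\times S^3$. This proves the ``only if'' part of Theorem~\ref{thm:main}.

\section{Constructing open books in dimension $4$}\label{sec:construction}

It is convenient to describe open books by functions.

\begin{definition}
A \introduce{book function} on a manifold $X$ is a smooth map $f\colon X\to\C$ that has $0$ as a regular value and no zeros on $\partial X$, and whose \introduce{argument} $f/|f|$ is a submersion to $S^1$ both on $X\setminus f^{-1}(0)$ and on $\partial X$. We say that $f$ \introduce{realizes} the class of its argument in $H^1(\partial X;\Z)$.
\end{definition}

By Ehresmann's theorem, a closed manifold has a book function exactly if it is an open book. The binding is $f^{-1}(0)$, which may be empty.

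\medskip
\paragraph{\textbf{Surgeries and gluings}}
We first show that the existence of book functions is preserved by the operations we need.

\begin{lemma}\label{lem:surgery}
If a closed $4$-manifold $M$ has a book function, then it has one with zeros in every component. Moreover, every manifold obtained from $M$ by a surgery on a $0$-sphere or a circle has a book function.
\end{lemma}

\begin{proof}
A component without zeros fibers over $S^1$. We may assume that the fiber is connected and that the monodromy is the identity on a ball. Then the fibration $\theta$ restricts to the projection on an embedded $S^1\times D^3$. Choose $g\colon D^3\to\C$ equal to $1$ near $\partial D^3$, with $0$ as a regular value and with non-empty zero set. Replacing $\theta$ by $(z,x)\mapsto zg(x)$ on $S^1\times D^3$ gives a book function with zeros.

A $0$-sphere can be isotoped into the binding, and then the surgery is achieved by attaching a $1$-handle to the page, as in Lemma~\ref{lem:handle}.

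Now let $\gamma$ be a circle in a component of $M$, disjoint from the binding. A meridian of the binding is null-homotopic in $M$, and the argument has degree one on it. So the page is connected, and after a homotopy the argument has degree one on $\gamma$. Hence $\gamma$ is homotopic to a section of the mapping torus. In dimension $4$ it is then isotopic to this section. For either framing, the section has a tubular neighborhood $S^1\times D^3$ on which the argument is the projection to $S^1$. The projection to $D^2$ extends the open book over $D^2\times S^2$.
\end{proof}

\begin{lemma}\label{lem:gluing}
Let $X'$ be obtained by cutting a $4$-manifold $X$ along a closed two-sided hypersurface $Y$ in its interior. Suppose that a book function on $X'$ realizes the same class on both copies of $Y$. Then $X$ has a book function that realizes the same class on $\partial X$.
\end{lemma}

\begin{proof}
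Homotopic fibrations of a closed $3$-manifold over $S^1$ are isotopic \cite{LB79}. So after an isotopy of the gluing map the two arguments agree on $Y$. They are submersions on $Y$, so we can choose collars on which they do not depend on the collar coordinate. Rescale the function to have absolute value $1$ on these collars and glue.
\end{proof}

\medskip
\paragraph{\textbf{Circle actions}}
Here the book functions are generic equivariant functions.

\begin{lemma}\label{lem:action}
Let $S^1$ act on $X$ without fixed points, and let $k\neq0$ be an integer divisible by the orders of all isotropy groups. Then every class $a\in H^1(\partial X;\Z)$ that takes the value $k$ on the loops $z\mapsto zx$ is realized by a book function. In particular, if $X$ is closed, then it has a book function.
\end{lemma}

\begin{proof}
Call a function $f$ equivariant if $f(zx)=z^kf(x)$. Averaging a closed $1$-form that represents $a$ gives an invariant closed form, whose value on the generator of the action is locally constant. Integrating it gives an equivariant map $\partial X\to S^1$ in the class $a$. Extend this map to an equivariant $f_0\colon X\to\C$ using an invariant collar and a cutoff function.

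By the slice theorem and the choice of $k$, for every interior point there is an equivariant function that is supported in the interior and does not vanish at that point. Choose finitely many such functions $f_1,\dots,f_r$ without a common zero on $f_0^{-1}(0)$. By Sard's theorem, $0$ is a regular value of $f=f_0+\sum c_jf_j$ for generic small $c\in\C^r$. The argument of $f$ has non-zero derivative along the orbits, so $f$ is a book function.
\end{proof}

In particular, $T^2\times D^2$ realizes every non-zero class $a$ on its boundary. Indeed, it has free circle actions whose orbits in the boundary have the classes $(1,0,0)$, $(0,1,0)$ and $(1,0,1)$, and $a$ is non-zero on one of them.

\medskip
\paragraph{\textbf{Circle bundles}}
Open books on circle bundles over closed $3$-manifolds can be pulled back from the base, compare \cite{CPV18}. We need a relative version that allows non-orientable bases. It amounts to a relative form of the theorems of Alexander \cite{Ale23} and of Berstein and Edmonds \cite{BE79}, which we prove directly.

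\begin{lemma}\label{lem:bundle}
Let $p\colon X\to N$ be a circle bundle with oriented total space over a connected $3$-manifold whose boundary is empty or consists of tori and Klein bottles. Let $b\in H^1(\partial N;\Z)$ be non-zero on every component. Then for all sufficiently large $n$ there is a book function on $X$ that realizes $n\,p^*b$.
\end{lemma}

\begin{proof}
On the $i$-th component of $\partial N$, the class $b$ is a positive multiple $m_i$ of the class of a fibration over $S^1$ with circle fibers. Fill these fibers with disks. This gives a closed manifold $\hat N$ in which $N$ is the exterior of an oriented link $C=\bigcup C_i$.

By the theorems of Lickorish \cite{Lic62,Lic63}, two closed connected $3$-manifolds that are both orientable or both non-orientable differ by removing and regluing disjoint solid tori. So there is a union $U\subset\hat N$ of solid tori, which we may take to lie in the interior of $N$, such that the closure of $\hat N\setminus U$ is the exterior of a link $L$ in $E\times S^1$. Here $E$ is $S^2$ or $\mathbf{RP}^2$. We orient $L$ and regard $\Lambda=C\cup L$ as a link in $E\times S^1$. After a small isotopy, its projection $c\colon\Lambda\to E$ is an immersion with transverse double points. Let $h\colon\Lambda\to S^1$ be the other projection.

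We construct an $S^1$-valued function $g$ near $c(\Lambda)$ such that the product $h\cdot(g\circ c)\colon\Lambda\to S^1$ has positive derivative everywhere. Near a double point, choose coordinates in which the two branches are the positively oriented axes, and put $g=e^{i\lambda(x_1+x_2)}$ with $\lambda$ large. Extend $g$ along the rest of $c(\Lambda)$ so that it turns sufficiently fast. An extra turn on a short arc raises the degree of $h\cdot(g\circ c)$ on one component of $\Lambda$ by one and leaves the others unchanged. So for all large $n$ we can arrange that the degree on $C_i$ is $nm_i$ for every $i$.

Extend $g$ to a smooth map $E\to\C$ with $0$ as a regular value. Then $f(x,z)=zg(x)$ is a book function on $E\times S^1$ whose argument has positive derivative along $\Lambda$. It therefore restricts to a book function on the complement of a thin tubular neighborhood of $\Lambda$, that is, on the closure of $N\setminus U$. This function realizes $nb$ on $\partial N$ and a non-zero class on every component of $\partial U$.

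Pull it back along $p$. As $X$ is oriented, the components of $p^{-1}(U)$ are copies of $T^2\times D^2$, and these realize every non-zero class. Lemma~\ref{lem:gluing} finishes the proof.
\end{proof}

\medskip
\paragraph{\textbf{Graph manifolds}}
It remains to make the boundary classes of adjacent pieces agree.

\begin{proposition}\label{prp:construction}
Every graph manifold has a book function.
\end{proposition}

\begin{proof}
We claim that each piece $X$ has a class $a_X\in H^1(\partial X;\Z)$, non-zero on every component, such that $na_X$ is realized by a book function for all large $n$.

Suppose that $X$ is a circle bundle. The components of $\partial X$ are aspherical with virtually abelian fundamental group, so they fiber over tori or Klein bottles. Since $p^*$ is injective on $H^1$, the claim follows from Lemma~\ref{lem:bundle}.

Suppose that $X$ has a circle action without fixed points. A boundary component $Y$ is then an aspherical Seifert fibered manifold, so the orbits represent a central element of infinite order in $\pi_1(Y)$. For $Y=T^3$ and $Y=T^3_-$, the center of $\pi_1(Y)$ injects into $H_1(Y;\Q)$. So some integral class on $Y$ is positive on the orbits. After scaling these classes, they take a common value $k$ that is divisible by the orders of all isotropy groups. The claim follows from Lemma~\ref{lem:action}.

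Now thicken each wall $Y$ to $Y\times[0,1]$. The adjacent pieces prescribe non-zero classes $a,a'\in H^1(Y;\Z)$ on its two ends. There is a circle bundle structure on $Y$ such that both classes are pulled back from the base. For $Y=T^3$, take a linear fibration whose fiber lies in $\ker a\cap\ker a'$. For $Y=T^3_-$, the projection of $T^2$ to one factor induces a fibration over the Klein bottle, and this is an isomorphism on $H^1(-;\Z)\cong\Z$. By Lemma~\ref{lem:bundle}, $Y\times[0,1]$ realizes $(na,na')$ for all large $n$.

Choose one $n$ that works for all pieces and all walls, and apply Lemma~\ref{lem:gluing}.
\end{proof}

The projection of a $T^3$-bundle over $S^1$ is a book function. So Proposition~\ref{prp:construction} and Lemma~\ref{lem:surgery} prove the ``if'' part of Theorem~\ref{thm:main}.

\section{Obstructions and stabilizations}\label{sec:applications}

Let $M$ be a connected open book. By Theorem~\ref{thm:main} there is a cobordism $V$ from a disjoint union $G$ of graph manifolds and $T^3$-bundles to $M$ that has only $1$- and $2$-handles. Seen from $M$, it has only $3$- and $4$-handles. So $\pi_1(M)\to\pi_1(V)$ is an isomorphism, and every map from $M$ to an aspherical complex extends over $V$.

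\medskip
\paragraph{\textbf{Invariants of open books}}
We prove the three parts of Theorem~\ref{thm:obstructions} in turn.

\begin{proof}[Proof of Theorem~\ref{thm:obstructions}(i)]
The manifold $V$ is homotopy equivalent to a complex $Z$ obtained from $G$ by attaching cells of dimension at most $2$. Let $q\colon Z\to K$ collapse to a point each wall, each orbit or fiber in the interior of a piece, and each fiber of a $T^3$-bundle. The space $K$ is compact and metrizable. It is a countable union of closed subsets of dimension at most $3$, so it has covering dimension at most $3$.

Each fiber of $q$ is a point, a circle, $T^3$ or $T^3_-$, and has a neighborhood that can be deformed into it within $Z$. As $q$ is closed, $K$ has an open cover by sets whose preimages lie in such neighborhoods. This cover has an open refinement that consists of four families of pairwise disjoint sets. Pulling back the unions of these families along $M\subset V\simeq Z\to K$ gives the required cover of $M$.

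The subgroups that occur are finitely generated and virtually abelian. A closed $n$-manifold covered by $n$ open sets with this property has vanishing simplicial volume \cite{Gro82} and vanishing minimal volume entropy \cite[Corollary~1.4]{BS25}. If it is aspherical, then its $L^2$-Betti numbers vanish \cite{Sau09}, and hence so does its Euler characteristic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstructions}(ii)]
A closed manifold of dimension at least $3$ with an $\mathcal F$-structure has non-negative Yamabe invariant \cite{PP03}. Non-negativity is preserved by disjoint unions and by surgeries of codimension at least $3$, see \cite{PY99} and \cite[Corollary~1.4]{ADH13}. So it suffices to find an $\mathcal F$-structure on $G$. Such a structure consists of torus actions on finite normal coverings of the members of an open cover, which are normalized by the deck groups and commute over the overlaps.

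On a $T^3$-bundle we make the monodromy linear and use the translations of the fibers. On a graph manifold we reduce the structure groups of the circle bundles to $\mathrm O(2)$. Then every piece has a circle action on a covering of degree at most $2$. Each boundary component of a piece is Seifert fibered with Euclidean base orbifold and Euler number zero. A flat connection therefore gives it a flat metric in which the local circle action is by translations. After an isotopy the gluing maps are affine. A neighborhood of each wall is now covered by $T^3\times[0,1]$, and the translation action of $T^3$ commutes with the circle actions coming from both sides.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstructions}(iii)]
Let $u\colon M\to\Sigma$ be the map and extend it over $V$. Regular fibers in $M$ and in $G$ are homologous in $V$. So it suffices to show that the fiber class of $u|_G$ is a sum of classes of tori in $H_2(G;\Z)$.

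Give $\Sigma$ a hyperbolic metric. Solvable subgroups of $\pi_1(\Sigma)$ are cyclic, and so are the normalizers of non-trivial cyclic subgroups. A map with cyclic image in $\pi_1(\Sigma)$ can be homotoped to factor through a closed geodesic or a point. We do this on the $T^3$-bundles. On the graph manifolds, we thicken each wall $Y$ to $Y\times[0,1]$ and homotope $u$ on each piece $X$ separately, extending the homotopies over the thickened walls.

If the orbits or fibers of $X$ have non-trivial image in $\pi_1(\Sigma)$, then the image of $\pi_1(X)$ is cyclic, and we move $u(X)$ into a closed geodesic. Otherwise we first make $u$ factor through a closed geodesic or a point on each component of $\partial X$. The restriction of $u$ to each orbit or fiber lifts to a loop in the hyperbolic plane, and we replace it by the constant map to the center of mass of this loop. Here the measures on the circles are given by the action, or by a Riemannian metric on $X$. The new map is smooth, constant on orbits or fibers, and homotopic to $u$ along geodesics. By convexity it still maps $\partial X$ into the same geodesics and points.

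Choose a regular value away from these finitely many geodesics and points. Its preimage is a closed oriented surface. The components that lie in pieces are foliated by circles, so they are tori. The other components lie in thickened walls, and both $H_2(T^3;\Z)$ and $H_2(T^3_-;\Z)\cong\Z$ are generated by tori.
\end{proof}

\medskip
\paragraph{\textbf{Manifolds without open books}}
The two parts of Theorem~\ref{thm:nonexistence} follow from parts (ii) and (iii) of Theorem~\ref{thm:obstructions}, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:nonexistence}(i)]
Suppose that $M$ is simply connected, symplectic with $b^+\geq2$, and an open book. It is a union of two copies of $P\times[0,1]$, so its signature vanishes by Novikov additivity. Its canonical class therefore has square $2\chi(M)>0$, and it is a Seiberg--Witten basic class by Taubes \cite{Tau94}. By LeBrun's curvature estimate \cite{LeB99}, a $4$-manifold with $b^+\geq2$ and a basic class of positive square has negative Yamabe invariant. This contradicts Theorem~\ref{thm:obstructions}(ii).

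Simply connected symplectic $4$-manifolds with signature zero and $b^+\geq2$ exist, see \cite{MT86,BH23}. By Freedman's theorem \cite{Fre82} they are homeomorphic to connected sums of copies of $S^2\times S^2$ or of $\CP\#\CPbar$. These sums arise from $S^4$ by surgeries on circles, so they are open books.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonexistence}(ii)]
Let $\ell$ be an odd prime. There is a finite $\ell$-group $\Gamma$ with non-trivial Bogomolov multiplier, that is, with a non-zero class in $H^2(\Gamma;\Q/\Z)$ that vanishes on all abelian subgroups \cite{Bog88}. So some $\beta\in H_2(\Gamma;\Z)$ is not a sum of classes of tori. Represent $\beta$ by a $\pi_1$-surjective map $S\to B\Gamma$ from a closed connected oriented surface, and let $\Sigma$ be a closed oriented surface of genus $2$. Surgeries on circles turn $\Sigma\times S\to\Sigma\times B\Gamma$ into a bordant map $X\to\Sigma\times B\Gamma$ that induces an isomorphism on fundamental groups.

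For every $Y$, the composition $X\#Y\to X\to\Sigma\times B\Gamma$ represents $[\Sigma]\times\beta$. A regular fiber of the map to $\Sigma$ therefore represents $\beta$ in $H_2(\Gamma;\Z)$. By Theorem~\ref{thm:obstructions}(iii), $X\#Y$ is not an open book.

The class $[\Sigma]\times\beta$ is torsion, so the simplicial volume of $X$ vanishes by Gromov's mapping theorem \cite{Gro82}.

The asymmetric signature is the image of the symmetric signature under a homomorphism \cite[\S29]{Ran98}. The symmetric signature is a bordism invariant and is multiplicative for products \cite{Ran80}. So it suffices to show that the symmetric signature of $S\to B\Gamma$ vanishes in $L^2(\Z\Gamma)$. This element has odd order, because $\Omega_2(B\Gamma)\cong H_2(\Gamma;\Z)$ is a finite $\ell$-group. On the other hand, the quadratic $L$-groups of a finite group have only $2$-primary torsion \cite{Wall76}, and they agree with the symmetric ones after inverting $2$ \cite{Ran80}. Hence the element is zero.
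\end{proof}

\medskip
\paragraph{\textbf{Connected sums}}
We use the following theorem of Kreck \cite{Kre99}, see also \cite{KPT22}. Two closed connected oriented $4$-manifolds with fundamental group $\pi$ and the same image of the fundamental class in $H_4(\pi;\Z)$ become diffeomorphic after adding suitable numbers of copies of $\CP$ and $\CPbar$ to each.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Clearly (ii) implies (i). If $M\#Y$ is an open book, then the map $M\#Y\to M\to B\pi$ extends over the cobordism $V$ associated with $M\#Y$. Its restriction to $G$ gives (iii).

Assume (iii). By surgeries on $0$-spheres over $B\pi$ we make $G$ connected and $\pi_1$-surjective, and by surgeries on circles we kill the kernel. The resulting manifold $M'$ has fundamental group $\pi$ and the same class in $H_4(\pi;\Z)$ as $M$. By Kreck's theorem,
\[
  M\#a\CP\#b\CPbar\;\cong\;M'\#a'\CP\#b'\CPbar .
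\]
Adding further summands to both sides, we may assume that $a'=b'$. The right-hand side is then obtained from $M'$ by surgeries on null-homotopic circles. By Theorem~\ref{thm:main} it is an open book.
\end{proof}

Since the binding was allowed to be empty throughout, we also obtain the following.

\begin{corollary}
The mapping torus of an orientation preserving diffeomorphism of a closed oriented $3$-manifold satisfies all conclusions of Theorem~\ref{thm:obstructions}. In particular its Yamabe invariant is non-negative.
\end{corollary}

Theorem~\ref{thm:main} characterizes open books by a construction. We do not claim that the obstructions in Theorem~\ref{thm:obstructions}, together with the asymmetric signature, form a complete set of invariants.

\end{document}
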